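\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Quartic double covers of large dimension]{Stable irrationality of quartic double covers of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the double cover of $\p^n$ branched along a very general quartic. We construct a quadric bundle over $\p^3$ without a rational section, and use it to degenerate the double cover to an affine variety carrying a nonzero symbol that vanishes at infinity. It follows that for every $n\geq 315$ the double cover has no decomposition of the diagonal, so it is neither stably nor retract rational. This was previously known for $n=3$ and $n=4$.
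\end{abstract}
\maketitle

\section*{Introduction}
This paper concerns the double covers of $\p^n$ branched along smooth quartic hypersurfaces. They are the del Pezzo manifolds of degree two. Their Fano index is $n-1$, which is exceeded only by quadrics and projective spaces. We ask whether a very general one is stably rational, and we answer this question in all but finitely many dimensions.

We work over $\C$, and we call a hypersurface very general if the coefficients of its equation are algebraically independent over $\Q$.

\begin{mainthm}
Let $n\geq 315$ and let $X$ be the double cover of $\p^n$ branched along a very general quartic. Then no odd multiple of the diagonal of $X$ admits a decomposition. In particular, $X$ is neither stably rational nor retract rational.
\end{mainthm}

The specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene and Pirutka \cite{CTP} has given the following low dimensional cases.

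\begin{thm}[\cite{Voi}, \cite{HPT}]
For $n=3$ and $n=4$ the double cover of $\p^n$ branched along a very general quartic is not stably rational.
\end{thm}

To our knowledge no case with $n\geq5$ had been established. The cases $5\leq n\leq 9$ were announced in \cite{Bea} and \cite{ST}, but the argument has a gap, see the introduction of \cite{HPT}. In the results of Schreieder \cite[Theorem 9.1]{Sch} and Moe \cite{Moe} on double covers, the degree of the branch divisor has to grow logarithmically with $n$.

For hypersurfaces the logarithmic bound was recently removed. Hotchkiss \cite{Hot} treated all degrees at least five, and B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} treated quartics. Liang and Xu \cite{LX} extended these results to characteristic two and to products of projective spaces. The work closest to ours is \cite{BBPZ}. There a quartic is degenerated to a quadric bundle over a Segre variety, and it is essential that the quadratic form in the normal directions is anisotropic. That form represents $1$. The equation of a double cover contains one more square $w^2$, which makes the form isotropic and destroys the obstruction. Our main new ingredient is a quartic whose normal form does \emph{not} represent $1$. This property comes from Hodge theory rather than from a monomial computation. We therefore also need a way to produce rather general rational functions, and not only monomials, in limits of quartics.

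In the first section we prove a Noether--Lefschetz theorem for symmetric double covers of $\p^3\times\p^3$. It yields an anisotropic form of rank five, which we embed in an anisotropic Pfister form.

In the second section we construct a family of quartic polynomials. Its limit is built from that form, from further diagonal terms of a larger Pfister form, and from terms that control the behaviour at infinity.

In the third section we show that the symbol of this Pfister form detects a nontrivial zero-cycle on the limit variety, and we deduce the main theorem.

\section{A quadric bundle over $\p^3$ without a rational section}

Let $E=\C^4$ and $\p=\p^3\times\p^3$, with homogeneous coordinates $(y,v)\in E\times E$. We write $y\cdot v$ for the product in $\operatorname{Sym}^2E$. Let $S_d$ be the space of forms of bidegree $(d,d)$. Let $\Sigma\subset S_2$ be the subspace of forms satisfying $G(y,v)=G(v,y)$. We begin with two algebraic observations.

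\begin{lem}\label{algebra}
Every $G\in\Sigma$ equals $\Psi(y\cdot v)$ for some quadratic form $\Psi$ on $\operatorname{Sym}^2E$. The multiplication map $S_1\otimes\Sigma\to S_3$ is surjective.
\end{lem}
\begin{proof}
The space $\Sigma$ is spanned by the forms
\begin{multline*}
\ell(y)^2m(v)^2+m(y)^2\ell(v)^2\\
=\bigl(\ell(y)m(v)+m(y)\ell(v)\bigr)^2-2\,\ell(y)\ell(v)\,m(y)m(v),
\end{multline*}
where $\ell,m\in E^*$. A symmetric bilinear form is a linear function of $y\cdot v$, so the first claim follows.

The space $S_3$ is spanned by products of three bilinear forms, each of them symmetric or alternating. Two of the three are of the same kind, and their product belongs to $\Sigma$.
\end{proof}

The system $\Sigma$ contains all the forms $\ell(y)^2\ell(v)^2$, so it has no base points. For general $G\in\Sigma$ the divisor $D=\{G=0\}$ is therefore smooth. Let $\nu\colon Y\to\p$ be the double cover $w^2=G$ and let $\iota$ be its involution. We identify $D$ with the ramification divisor. Let $H^-$ be the anti-invariant part of $H^6(Y,\Q)$. As $\iota$ acts trivially on $D$, the Gysin sequence identifies $H^-$ with the anti-invariant part of $H^6(Y\setminus D,\Q)$.

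Let $\Theta$ be a generator of $H^0(\p,\Omega^6_\p(4,4))$. The next lemma is the version for double covers of Griffiths' description of the Hodge filtration \cite{Gri}.

\begin{lem}\label{poles}
The classes of the forms $N\Theta/w^5$ with $N\in S_1$ span $F^4H^-_\C$. The classes of the forms $N\Theta/w^7$ with $N\in S_3$ span $F^3H^-_\C$.
\end{lem}
\begin{proof}
Let $\mathcal A^j$ be the anti-invariant part of $\nu_*\Omega^j_Y$. For $m\geq0$ let $\mathcal B^j_m\cong\Omega^j_\p(2m+1,2m+1)$ be the sheaf of forms that are locally equal to $\eta/w^{2m+1}$, with $\eta$ a holomorphic $j$-form on $\p$. Consider the complex
\[
\mathcal G^q=\bigl(\mathcal B^q_0\to\mathcal B^{q+1}_1\to\dots\to\mathcal B^6_{6-q}\bigr)
\]
in degrees $q,\dots,6$. It contains $\mathcal A^{\geq q}$. Up to nonzero constants, the differentials of $\mathcal G^q/\mathcal G^{q+1}$ are given by $\eta\mapsto dG\wedge\eta \bmod G$. Since $dG$ vanishes nowhere on $D$, this quotient is a resolution of the sheaf of forms
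\[
(dG\wedge\beta+G\gamma)/w=2\,dw\wedge\beta+w\gamma,
\]
which is $\mathcal A^q$. By descending induction on $q$, the inclusion $\mathcal A^{\geq q}\subset\mathcal G^q$ is a quasi-isomorphism. Hence $F^qH^-_\C=\mathbb H^6(\p,\mathcal G^q)$.

By the formulas of Bott and K\"unneth the sheaves $\mathcal B^j_m$ have no higher cohomology. So $\mathbb H^6(\p,\mathcal G^q)$ is spanned by the global sections of $\mathcal B^6_{6-q}$. We take $q=4$ and $q=3$.
\end{proof}

We now apply the infinitesimal method of \cite{CGGH}. Lemma \ref{algebra} ensures that the symmetric deformations are sufficient.

\begin{prop}\label{NL}
There exists $G\in\Sigma$ such that $D$ is smooth and $H^-$ contains no nonzero class of type $(3,3)$.
\end{prop}
\begin{proof}
Choose a ball in $\Sigma$ over which $D$ is smooth, and trivialize the local system $H^-$ on it. For $\gamma\in H^-$, the locus where $\gamma$ has type $(3,3)$ is a closed analytic subset. By Baire's theorem it is enough to show that $\gamma=0$ whenever this locus is the whole ball.

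In that case $\gamma$ is orthogonal to $F^4H^-_\C$ at every point of the ball. So
\[
\langle\gamma,[N\Theta/w^5]\rangle=0\qquad\text{for all }N\in S_1.
\]
This pairing is the integral of $NG^{-5/2}\Theta$ over a cycle in $Y\setminus D$. When $G$ varies slightly, we may keep the image of the cycle in $\p\setminus D$ fixed. Differentiating in a direction $G'\in\Sigma$ gives $\langle\gamma,[NG'\Theta/w^7]\rangle=0$. By Lemmas \ref{algebra} and \ref{poles}, the class $\gamma$ is orthogonal to $F^3H^-_\C$. Being real, it is also orthogonal to the conjugate subspace. These two subspaces span $H^-_\C$, so $\gamma=0$.
\end{proof}

From now on we put $y=(1,y_2,y_3,y_4)$ and $K_0=\C(y_2,y_3,y_4)$.

\begin{thm}\label{aniso}
There exists a quadratic form $\Psi$ on $\operatorname{Sym}^2E$ such that the form
\[
\psi(w,v)=w^2+\Psi(y\cdot v)
\]
in the five variables $w,v_1,\dots,v_4$ is anisotropic over $K_0$.
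\end{thm}
\begin{proof}
Take $G$ as in Proposition \ref{NL} and write $G=\Psi(y\cdot v)$. Let $i$ be the inclusion of $\p\setminus D$ in $\p$. There is an exact sequence of sheaves
\[
0\to\Z/2\to\nu_*(\Z/2)\to i_!(\Z/2)\to0 .
\]
The variety $\p\setminus D$ is smooth and affine of dimension $6$, so $H^5_c(\p\setminus D,\Z/2)=0$. It follows that $\nu^*$ is injective on $H^6(\p,\Z/2)$ and that $H^5(Y,\Z/2)=0$. In particular $H^6(Y,\Z)$ has no $2$-torsion.

Suppose that $\psi$ has an isotropic vector $(w,v)$. Then $v\neq0$, and $(\sqrt{-1}\,w,v)$ defines a rational section of the first projection $Y\to\p^3$. Let $Z\subset Y$ be the closure of its image. The class $[Z]-[\iota Z]$ is anti-invariant and of type $(3,3)$. It is therefore torsion, necessarily of odd order. Hence
\[
\nu^*\nu_*[Z]=[Z]+[\iota Z]\equiv0\pmod 2,
\]
and so $\nu_*[Z]\equiv0\pmod2$. This is impossible, because $\nu_*[Z]$ has intersection number $1$ with $\{pt\}\times\p^3$.
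\end{proof}

We fix such a form $\Psi$ and write $\Psi(y\cdot v)=\sum_{i,l=1}^4g_{il}v_iv_l$. The coefficients $g_{il}=g_{li}$ are polynomials of degree at most two in $y_2,y_3,y_4$.

\subsection{Embedding of $\psi$ in a Pfister form}

All fields below contain $\C$. We write
\[
\pf{c_1,\dots,c_m}=\langle1,c_1\rangle\otimes\dots\otimes\langle1,c_m\rangle .
\]
Put $[m]=\{1,\dots,m\}$. This form has an orthogonal basis $\varepsilon_I$, $I\subset[m]$, on which it takes the values $c_I=\prod_{i\in I}c_i$. We use the following standard facts \cite[Chapters VI, IX and X]{Lam}.

\begin{enumerate}
\item[(Q1)] An isotropic Pfister form is hyperbolic. An anisotropic form stays anisotropic over a purely transcendental extension.
\item[(Q2)] Let $q$ be a diagonal form whose coefficients are units for a discrete valuation with uniformizer $c$. If the reduction of $q$ is anisotropic, then so is $q\perp cq$.
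\item[(Q3)] (Subform theorem.) Let $\varphi$ be a nondegenerate form of rank at least two which is not a hyperbolic plane. Suppose that an anisotropic form $q$ becomes hyperbolic over the function field of the quadric $\varphi=0$. If $q$ and $\varphi$ have a common nonzero value, then $\varphi$ is a subform of $q$.
\end{enumerate}

The idea of embedding an anisotropic form in an anisotropic Pfister form over a field extension is due to Hoffmann \cite{Hof}, see also Hoffmann and Izhboldin \cite{HI}. We need explicit formulas for such an embedding.

For $1\leq i\leq4$ and $I\subset[i-1]$ with $|I|\geq2$, let $\xi_{i,I}$ be a new variable. There are five of these, and we call them the \emph{free} $\xi$'s. We define $\xi_{i,\{l\}}$ for $l<i$, and then $c_i$, by recursion on $i$ and $l$:
\begin{align}
c_l\,\xi_{i,\{l\}}&=g_{il}-\sum_{\emptyset\neq I\subset[l-1]}c_I\,\xi_{i,I}\,\xi_{l,I},\label{rec1}\\
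c_i&=g_{ii}-\sum_{\emptyset\neq I\subset[i-1]}c_I\,\xi_{i,I}^2.\label{rec2}
\end{align}
In the space of the form $\pi=\pf{c_1,\dots,c_4}$ consider the vectors
\[
e_0=\varepsilon_\emptyset,\qquad
e_i=\varepsilon_{\{i\}}+\sum_{\emptyset\neq I\subset[i-1]}\xi_{i,I}\,\varepsilon_I\quad(1\leq i\leq4).
\]
The recursion says precisely that
\begin{equation}\label{isom}
\pi(we_0+v_1e_1+\dots+v_4e_4)=w^2+\Psi(y\cdot v).
\end{equation}

\begin{prop}\label{pfister}
The elements $c_i$ are nonzero, so the recursion is well defined. The form $\pi$ is anisotropic over the field generated over $K_0$ by the free $\xi$'s.
\end{prop}
\begin{proof}
Let $K_i$ be generated over $K_0$ by the free $\xi_{l,I}$ with $l\leq i$. Let $\psi_i$ be the restriction of $\psi$ to the variables $w,v_1,\dots,v_i$. We prove by induction that $c_i\neq0$ and that $\pi_i=\pf{c_1,\dots,c_i}$ is anisotropic over $K_i$. We start from $\pi_0=\psi_0=\langle1\rangle$.

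Over $K_{i-1}$ the vectors $e_0,\dots,e_{i-1}$ give a decomposition $\pi_{i-1}=\psi_{i-1}\perp\rho$, where $\rho$ has rank $2^{i-1}-i$. Consider the vectors $\eta$ in the space of $\pi_{i-1}$ such that
\[
\langle\eta,e_0\rangle=0,\qquad\langle\eta,e_l\rangle=g_{il}\quad(1\leq l<i).
\]
They form a translate of the space of $\rho$ by a vector $\eta_0$ in the space of $\psi_{i-1}$. The free $\xi_{i,I}$ are affine coordinates on this translate, and $e_i-\varepsilon_{\{i\}}$ is its generic point. Put $a=g_{ii}-\pi_{i-1}(\eta_0)$. Then
\[
\psi_i\cong\psi_{i-1}\perp\langle a\rangle,\qquad c_i=a-\rho(\zeta),
\]
where $\zeta$ is the generic vector of $\rho$. The form $\psi_i$ is anisotropic over $K_i$ by Theorem \ref{aniso} and (Q1). So $a\neq0$ and $c_i\neq0$.

If $i\leq2$, then $\pi_i$ contains the anisotropic form $\psi_i$, whose rank is more than half that of $\pi_i$. Hence $\pi_i$ is not hyperbolic, and it is anisotropic by (Q1).

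Let $i\geq3$, so that $\rho\neq0$, and put $\varphi=\rho\perp\langle-a\rangle$. We apply (Q2) to $\pi_i=\pi_{i-1}\perp c_i\pi_{i-1}$ and to a prime factor of the polynomial $c_i\in K_{i-1}[\zeta]$. If $\varphi$ is a hyperbolic plane, then $c_i$ has a simple linear factor with residue field $K_{i-1}$, and we are done. Otherwise $c_i$ is irreducible, and the residue field is the function field of the quadric $\varphi=0$. Suppose that $\pi_{i-1}$ is isotropic over this field. The forms $\varphi$ and $\pi_{i-1}$ both take the values of $\rho$. By (Q1) and (Q3), $\rho\perp\langle-a\rangle$ is a subform of $\psi_{i-1}\perp\rho$. By Witt cancellation $\psi_{i-1}$ represents $-a$. Then $\psi_i$ is isotropic, a contradiction.
\end{proof}

\section{Degenerations of quartic polynomials}

Fix $n\geq315$ and write
\begin{equation}\label{n}
n=4r+103+e,\qquad r\geq53,\quad 0\leq e\leq3.
\end{equation}
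Consider the affine space $\A^{r+8}$ whose coordinates are $y_2,y_3,y_4$, the five free $\xi$'s and new variables $x_1,\dots,x_r$. We call these the \emph{base coordinates}. Let $h_1,\dots,h_{12}$ denote the three $y_i$, the five free $\xi$'s and the four functions $1/c_i$. We put
\[
A=\C[h_1,\dots,h_{12},x_1^{\pm1},\dots,x_r^{\pm1}],\qquad B=\Spec A.
\]
By \eqref{rec1} and \eqref{rec2}, the ring $A$ contains all the $\xi_{i,I}$ and $c_i$. It is obtained from the polynomial ring in the base coordinates by inverting successively $x_1\cdots x_r,c_1,\dots,c_4$. So $B$ is an open subset of $\A^{r+8}$.

We will embed $B$ in $\A^n$ by adjoining functions one at a time, in such a way that each new function satisfies two quadratic equations. For a vector subspace $L\subset A$ containing $1$, let $L^d$ be the span of the products of $d$ elements of $L$.

\begin{df}
Let $z_0=x_1x_2$ and let $z_1,\dots,z_M\in A$. Let $L_i$ be the $\C$-span of $1$, the base coordinates and $z_0,\dots,z_i$. We call $z_0,\dots,z_M$ a \emph{chain} with \emph{costs} $\mu_1,\dots,\mu_M$ if for every $i\geq1$ there are $p_i,p_i'\in L_{i-1}$ such that
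\[
p_iz_i\in L_{i-1}^2,\qquad p_i'z_i\in L_{i-1}^2,\qquad\mu_i=p_ip_i'.
\]
An element of $A$ has \emph{type} $J\subset[r]$ if it is the product of $x_J=\prod_{j\in J}x_j$ and the square of a unit.
\end{df}

\begin{lem}\label{move}
Let $z_0,\dots,z_M$ be a chain and let $b\in A$. Suppose that $c,p,p',bp,bp'\in L_M$. Then the chain can be extended by $bc$ with cost $pp'$. If $b$ is a unit, the chain can instead be extended by $c/b$ with cost $b^2pp'$.
\end{lem}
\begin{proof}
We have $p\,(bc)=(bp)\,c$ and $(bp)(c/b)=p\,c$, and likewise for $p'$.
\end{proof}

In this situation we say that we multiply or divide by $b$ \emph{using the pair} $(p,p')$. Next we count how many arithmetic operations we need. Taking $\C$-linear combinations is not counted.

\begin{lem}\label{count}
Starting from $1$ and the base coordinates, one can obtain the functions
\[
1/c_1,\ \dots,\ 1/c_4,\qquad 1/x_1,\qquad x_1y_i,\quad x_2y_i\quad(i=2,3,4)
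\]
by $48$ operations, each of which is a multiplication or a division by a unit of $A$.
\end{lem}
\begin{proof}
Six multiplications give the products $y_iy_l$, and hence all the $g_{il}$. To run the recursion \eqref{rec1}, \eqref{rec2} we need:
\begin{itemize}
\item the $4$ products $c_I$ with $I\subset[3]$, $|I|\geq2$;
\item the $5$ products $c_I\xi_{i,I}$ with $|I|\geq2$ (for $|I|=1$ this product is the right hand side of \eqref{rec1});
\item the products $(c_I\xi_{i,I})\,\xi_{l,I}$ with $l\leq i$ and $\emptyset\neq I\subset[l-1]$, of which there are $1+4+11=16$;
\item the $6$ divisions by $c_l$ that give the $\xi_{i,\{l\}}$.
\end{itemize}
The functions in the statement then take $5$ divisions and $6$ multiplications. The total is $6+31+11=48$.
\end{proof}

\begin{prop}\label{chain}
There is a chain $z_0,\dots,z_M$ with $M=3r+91+e$ such that:
\begin{enumerate}
\item the space $L_M$ contains all the functions $h_l$, $1/x_j$, $x_1y_i$ and $x_2y_i$;
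\item the costs have pairwise different types, each with one or two elements, and none of them equal to $\{1,j\}$ with $j\geq6$.
\end{enumerate}
\end{prop}
\begin{proof}
In this proof we put $x_0=1$. We apply Lemma \ref{move} repeatedly, always using a pair of the form $(x_i,x_{i'})$.

\emph{Step 1:} We adjoin the $2r-4$ products
\[
x_1x_3,\ x_2x_3,\ x_2x_4,\ x_3x_4,\ \dots,\ x_{r-2}x_r,\ x_{r-1}x_r
\]
in this order. To get $x_jx_{j+2}$, for $1\leq j\leq r-2$, we multiply by $x_j$ using $(x_{j-1},x_{j+1})$. To get $x_jx_{j+1}$, for $2\leq j\leq r-1$, we multiply by $x_j$ using $(x_{j-2},x_{j-1})$. Each time, the product of $x_j$ with a member of the pair is a base coordinate, or $z_0$, or an earlier term of the list.

\emph{Step 2:} We adjoin the $r-1$ functions $1/x_2,\dots,1/x_r$. For $j<r$ we divide by $x_j$ using $(x_{j-2},x_{j+1})$. For $j=r$ we use $(x_{r-2},x_{r-1})$.

\emph{Step 3:} We number the operations of Lemma \ref{count} by $j=4,\dots,51$ and perform them in order. Note that $j+2\leq r$. Operation $j$ produces $bc$ or $c/b$ from functions $b,c$ that we already have. We first adjoin $x_jb$, multiplying by $x_j$ using $(x_{j-2},x_{j+2})$. Then we multiply or divide $c$ by $b$ using $(x_0,x_j)$. This adds $96$ terms.

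\emph{Step 4:} We adjoin the function $0$ exactly $e$ times, using the first $e$ of the pairs $(x_2,x_7)$, $(x_2,x_8)$, $(x_2,x_9)$.

The length is as stated and (1) holds. A pair $(x_i,x_{i'})$ gives a cost of type $\{i,i'\}\setminus\{0\}$. In Step 1 the indices differ by $1$ or $2$. In Step 2 they differ by $3$, except for the pair $(x_{r-2},x_{r-1})$, which does not occur in Step 1. In Step 3 they are either positive and differ by $4$, or equal to $0$ and $j\geq4$. In Step 4 they are at least $2$ and differ by at least $5$. No pair is repeated within a step, so (2) follows.
\end{proof}

We fix this chain and define
\begin{equation}\label{H}
H=\sum_{j=1}^r\Bigl(x_jx_{j+1}x_{j+2}+\frac1{x_jx_{j+1}x_{j+3}}\Bigr)+\sum_{l=1}^{12}x_1x_{l+5}\,h_l^2,
\end{equation}
where $x_{r+j}=x_j$. By Proposition \ref{chain} we have $H\in L_M^4$. Let $V=B\times\A^{M+4}$, with coordinates $v_1,\dots,v_4,t_1,\dots,t_M$ on the second factor. By \eqref{n} we have $\dim V=r+8+M+4=n$. On $V$ we consider the function
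\begin{equation}\label{Phi}
\Phi=\Psi(y\cdot v)+\sum_{i=1}^M\mu_it_i^2+H.
\end{equation}

The next theorem shows that $\Phi$ is a limit of quartics. For the terms $\mu_it_i^2$ we use products of two quadrics and weights on the normal coordinates, as is done for Segre varieties in \cite[Section 4]{BBPZ}. The first relation $z_0=x_1x_2$ needs a different treatment, and this is where $\Psi$ enters.

\begin{thm}\label{limit}
There exist a polynomial $f$ of degree at most four in $n$ variables over $\C[\tau^{\pm1}]$, and an open immersion $\theta\colon V_{\C[\tau^{\pm1}]}\to\A^n_{\C[\tau^{\pm1}]}$ over $\C[\tau^{\pm1}]$, such that
\[
f\circ\theta\in\cO(V)[\tau]\qquad\text{and}\qquad f\circ\theta\equiv\Phi\pmod\tau.
\]
\end{thm}
\begin{proof}
As coordinates on $\A^n$ we take the base coordinates together with $Z_0,\dots,Z_M$ and $T_2,T_3,T_4$. An element of $L_i^d$ has a \emph{lift}: a polynomial of degree at most $d$ in the base coordinates and $Z_0,\dots,Z_i$, which gives that element when each $Z_l$ is replaced by $z_l$. We choose:
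\begin{itemize}
\item lifts $P_i,P_i'$ of $p_i,p_i'\in L_{i-1}$;
\item lifts $Q_i,Q_i'$ of $p_iz_i,p_i'z_i\in L_{i-1}^2$;
\item lifts $u_i,u_i'$ of $x_1y_i,x_2y_i\in L_M$ for $i=2,3,4$;
\item a lift $\widetilde H$ of $H\in L_M^4$.
\end{itemize}
The entries of the vectors
\[
u=(x_1,u_2,u_3,u_4),\quad u'=(x_2,u_2',u_3',u_4'),\quad T=(Z_0,T_2,T_3,T_4)
\]
have degree at most one. We put $d_i=2M+1-i$ for $0\leq i\leq M$ and define
\begin{multline*}
f=\tau^{-2d_0}\,\Psi(y\cdot T-u\cdot u')\\
+\sum_{i=1}^M\tau^{-2d_i}(P_iZ_i-Q_i)(P_i'Z_i-Q_i')+\widetilde H.
\end{multline*}
This polynomial has degree at most four.

The map $\theta$ preserves the base coordinates. Its other components are defined successively by
\begin{align*}
Z_0&=z_0+\tau^{d_0}v_1,\\
Z_i&=z_i+\tau^{d_i}t_i&&(1\leq i\leq M),\\
T_i&=x_2u_i+x_1u_i'-x_1x_2y_i+\tau^{d_0}v_i&&(i=2,3,4).
\end{align*}
These formulas are triangular. When $\tau$ is invertible they define an isomorphism onto the open subset $B\times\A^{M+4}$ of $\A^n$. We now substitute them in $f$ and compute in $\cO(V)[\tau]$.

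For $l<i$ we have $Z_l\equiv z_l\pmod{\tau^{d_i+1}}$. Hence
\[
P_iZ_i-Q_i\equiv p_i(z_i+\tau^{d_i}t_i)-p_iz_i=\tau^{d_i}p_it_i\pmod{\tau^{d_i+1}},
\]
and similarly for $P_i'Z_i-Q_i'$. So the $i$-th term of the sum is regular at $\tau=0$, with value $\mu_it_i^2$. Clearly $\widetilde H\equiv H\pmod\tau$.

The equality $T=x_2u+x_1u'-x_1x_2y+\tau^{d_0}v$ holds in all four entries. In the first entry it is the formula for $Z_0$. Therefore
\[
y\cdot T-u\cdot u'=\tau^{d_0}\,y\cdot v-(u-x_1y)\cdot(u'-x_2y).
\]
Both $u-x_1y$ and $u'-x_2y$ are divisible by $\tau^{d_M}$, and $2d_M=d_0+1$. So the first term of $f$ is regular at $\tau=0$, with value $\Psi(y\cdot v)$.
\end{proof}

\section{The limit variety and the irrationality of the double cover}

Let $W$ be an integral variety over an algebraically closed field $k$. The diagonal defines a zero-cycle $\delta_W$ on $W_{k(W)}$. For proper $W$, one says that $m$ times the diagonal admits a decomposition if $m\delta_W$ lies in the image of $\CH_0(W)\to\CH_0(W_{k(W)})$. We are ready to prove the main theorem.

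\begin{thm}\label{main}
Let $n\geq315$ and let $X$ be the double cover of $\p^n$ branched along a very general quartic. Then no odd multiple of the diagonal of $X$ admits a decomposition. In particular, $X$ is neither stably rational nor retract rational.
\end{thm}

The argument runs as follows. We consider the affine variety $U$ given by $w^2+\Phi=\lambda^2$. The left hand side is a value of a Pfister form. At a point over a complete valued field where this form is anisotropic, its terms cannot cancel, so all of them are integral. The function $H$ was chosen so that the point is then integral. Thus the symbol of the Pfister form vanishes at infinity (Lemma \ref{bounded}), although it is nonzero (Lemma \ref{nonzero}). It therefore detects $\delta_U$ (Proposition \ref{delta}), and Theorem \ref{limit} carries this over to $X$. The use of such symbols goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and their vanishing along the boundary is the basis of Schreieder's method \cite{Sch}.

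We first recall the tools. We call $W$ \emph{obstructed} if $\delta_W\neq0$ in $\CH_0(W_{k(W)})/2$. A variety with an obstructed open subset is clearly obstructed. The following results of Lange and Schreieder do not require properness.

\begin{lem}[{\cite[Lemmas 3.6(e) and 3.8]{LS}}]\label{spec}
\leavevmode
\begin{enumerate}
\item Being obstructed is invariant under extensions of algebraically closed fields.
\item Consider a flat separated scheme of finite type over a discrete valuation ring, with nonempty geometrically integral fibres. If the geometric special fibre is obstructed, then so is the geometric generic fibre.
\end{enumerate}
\end{lem}

We also use two facts on Milnor $K$-theory of fields $F$ containing $\C$.
\begin{enumerate}
\item[(K1)] The symbol $\{a_1,\dots,a_m\}$ vanishes in $K^M_m(F)/2$ if and only if the form $\pf{a_1,\dots,a_m}$ is isotropic \cite{EL}.
\item[(K2)] (Reciprocity.) Let $C$ be a smooth projective curve over $F$ and let $\beta\in K^M_{m+1}(F(C))$. Then $\sum_QN_{F(Q)/F}\,\partial_Q\beta=0$, where $Q$ runs over the closed points of $C$ \cite[Section 7.4]{GS}.
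\end{enumerate}

\subsection{The affine variety $U$}

Let $\lambda$ be a new variable and let $k$ be an algebraic closure of $\C(\lambda)$. We put
\[
U=\{w^2+\Phi=\lambda^2\}\subset V_k\times\A^1_k.
\]
As a polynomial in the $v_i$ and $t_i$, the function $\lambda^2-\Phi$ has degree two, and its quadratic part has rank greater than one. So it is not a square, and $U$ is integral. Let
\[
\Pi=\pf{c_1,\dots,c_4,x_1,\dots,x_r},\qquad
\alpha=\{c_1,\dots,c_4,x_1,\dots,x_r\}.
\]
The entries are units on $B$. Hence each point $P$ of $U$ with values in a field $F$ gives a class $\alpha(P)\in K^M_{r+4}(F)/2$.

\begin{lem}\label{bounded}
Let $F$ be a complete discretely valued field whose valuation ring $\cO_F$ contains $k$. If $P\in U(F)$ and $\alpha(P)\neq0$, then $P\in U(\cO_F)$.
\end{lem}
\begin{proof}
We use a standard observation, which also plays a role in \cite{Hot} and \cite{BBPZ}. If $\langle a_1,\dots,a_m\rangle$ is anisotropic over $F$, then
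\begin{equation}\label{min}
\ord\Bigl(\sum_i a_is_i^2\Bigr)=\min_i\ord(a_is_i^2)\qquad\text{for all }s_i\in F.
\end{equation}
Indeed, suppose that the minimum is attained at $i=1$, with $s_1\neq0$, and that the sum equals $\epsilon a_1s_1^2$ with $\ord\epsilon>0$. By Hensel's lemma $1-\epsilon$ is a square. Replacing $s_1$ by $s_1\sqrt{1-\epsilon}$ gives an isotropic vector.

We evaluate all functions at $P$. Let $s_I$ be the coordinates of the vector $we_0+\sum v_ie_i$ in the basis $\varepsilon_I$. By \eqref{isom} and \eqref{Phi}, the equation of $U$ reads
\begin{equation}\label{sphere}
\sum_{I\subset[4]}c_Is_I^2+\sum_{i=1}^M\mu_it_i^2+H=\lambda^2.
\end{equation}
Each term $\mu_it_i^2$, and each of the $2r+12$ terms of \eqref{H}, is the product of a square and a monomial $x_J$ with $J\neq\emptyset$. The sets $J$ are pairwise different. To see this, note that the first sum in \eqref{H} gives $2r$ different sets with three elements, that the second gives the sets $\{1,l+5\}$, and apply Proposition \ref{chain}(2).

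So the left hand side of \eqref{sphere} is a value of a diagonal subform of $\Pi$. This subform is anisotropic over $F$ by (K1). As $\ord\lambda=0$, formula \eqref{min} shows that every term is integral.

In particular the $2r$ elements $x_jx_{j+1}x_{j+2}$ and $(x_jx_{j+1}x_{j+3})^{-1}$ are integral. Their product is $1$, so they are units. Hence every quotient $x_{j+2}/x_{j+3}$ is a unit. All the $x_j$ thus have the same valuation, and it is zero. The terms $x_1x_{l+5}h_l^2$ now show that the $h_l$ are integral. So $P$ lies over a point of $B(\cO_F)$.

It follows that the $c_I$ and $\mu_i$ are units and that the $\xi_{i,I}$ are integral. Hence the $s_I$ and $t_i$ are integral. Finally,
\[
s_\emptyset=w,\qquad s_{\{l\}}=v_l+\sum_{i>l}\xi_{i,\{l\}}v_i,
\]
so $w,v_4,v_3,v_2,v_1$ are integral as well.
\end{proof}

The next proof degenerates $U$ to a quadric bundle with a section, as in \cite[Section 6]{Sch}.

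\begin{lem}\label{nonzero}
The class $\alpha$ is nonzero in $K^M_{r+4}(k(U))/2$.
\end{lem}
\begin{proof}
By Proposition \ref{pfister}, (Q2) and (Q1), the form $\Pi$ is anisotropic over $\C(V)$. So $\alpha$ is nonzero over $\C(V)$ by (K1).

Suppose that $\alpha$ vanishes over $k(U)$. The variety $U$ is defined over $\C(\lambda)$, and $\alpha$ already vanishes over $k'(U)$ for some finite extension $k'$ of $\C(\lambda)$. Let $R\subset k'$ be a discrete valuation ring lying over $\lambda=\infty$. Its residue field is $\C$. The substitution $w=\lambda+w'/\lambda$ turns the equation of $U$ into
\[
2w'+\lambda^{-2}w'^2+\Phi=0.
\]
This defines a subscheme of $V_R\times\A^1_R$ which is smooth over $R$ along its special fibre. That fibre is given by $2w'+\Phi=0$, so it is isomorphic to $V$. Its generic point defines a discrete valuation of $k'(U)$ with residue field $\C(V)$, for which the entries of $\alpha$ are units. The specialization map of Milnor $K$-theory shows that $\alpha$ vanishes over $\C(V)$, a contradiction.
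\end{proof}

\begin{prop}\label{delta}
The variety $U$ is obstructed.
\end{prop}
\begin{proof}
Let $F=k(U)$. We use an affine version of Merkurjev's pairing \cite{Mer}. For a closed point $P$ of $U_F$ put
\[
\chi(P)=N_{F(P)/F}\,\alpha(P)\in K^M_{r+4}(F)/2,
\]
and extend $\chi$ linearly to zero-cycles. Then $\chi(\delta_U)=\alpha$, which is nonzero by Lemma \ref{nonzero}. It remains to show that $\chi$ respects rational equivalence.

Let $C\subset U_F$ be a closed integral curve and let $q\in F(C)^*$. Let $\widetilde C$ be the normalization of $C$, and let $\overline C\supset\widetilde C$ be its smooth projective model. Put $\beta=\{q\}\cdot\alpha|_{F(C)}$. For $Q\in\widetilde C$ the entries of $\alpha$ are units at $Q$, so $\partial_Q\beta=\ord_Q(q)\,\alpha(Q)$ modulo $2$.

Let $Q\in\overline C\setminus\widetilde C$. Then some regular function on $U$ has a pole at $Q$. By Lemma \ref{bounded}, the class $\alpha$ vanishes over the completion of $F(C)$ at $Q$. Hence $\partial_Q\beta=0$ modulo $2$. The projection formula and (K2) now give
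\[
\chi(\operatorname{div}q)=\sum_{Q\in\widetilde C}\ord_Q(q)\,N_{F(Q)/F}\,\alpha(Q)
=\sum_{Q\in\overline C}N_{F(Q)/F}\,\partial_Q\beta=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $f$ and $\theta$ from Theorem \ref{limit}, and consider the scheme
\[
\mathcal U=\{w^2=\lambda^2-f\circ\theta\}\subset V_{k[[\tau]]}\times\A^1 .
\]
It is finite and flat over $V_{k[[\tau]]}$, hence flat over $k[[\tau]]$. Its special fibre is $U$. Let $K$ be an algebraic closure of $k((\tau))$. If $\lambda^2-f\circ\theta$ were a square in $K(V)$, it would be a square in the normal ring $\cO(V)\otimes_\C k[[\tau^{1/m}]]$ for some $m$. Then $\lambda^2-\Phi$ would be a square, which it is not. So $\mathcal U_K$ is integral. By Proposition \ref{delta} and Lemma \ref{spec} it is obstructed. The map $\theta$ identifies it with an open subset of the integral variety
\[
W=\{w^2=\lambda^2-f\}\subset\A^{n+1}_K,
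\]
so $W$ is obstructed too.

Let $g$ be a polynomial of degree four in $n$ variables whose coefficients are independent variables over $K$. Consider the flat family
\[
w^2=\lambda^2-f+\sigma g
\]
over the local ring at $\sigma=0$. Its special fibre is a base change of $W$, so its geometric generic fibre is obstructed by Lemma \ref{spec}. The coefficients of $\lambda^2-f+\sigma g$ are algebraically independent over $\Q$. Let $X^\circ\subset X$ be the preimage of $\A^n\subset\p^n$. Both $X^\circ$ and this geometric generic fibre are base changes of the geometric generic affine quartic double cover over $\Q$. By Lemma \ref{spec}(1), the variety $X^\circ$ is obstructed.

Suppose that $m\delta_X$ comes from a class $z\in\CH_0(X)$, with $m$ odd. As $X$ is a Fano manifold, all its points are rationally equivalent. So we may assume that $z$ is supported on $X\setminus X^\circ$. Restricting to $X^\circ$ gives $m\delta_{X^\circ}=0$, a contradiction.

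Finally, a stably rational variety is retract rational, and a retract rational variety admits a decomposition of the diagonal \cite[Lemma 2.4]{Sch}.
\end{proof}

\begin{rem}
A dominant rational map $\p^n\dashrightarrow X$ of degree $m$ gives a decomposition of $m$ times the diagonal. So for $X$ as in Theorem \ref{main} every such map has even degree.
\end{rem}

\begin{rem}
The bound $315$ comes from the count in Lemma \ref{count}, which we have not optimized. Our argument leaves the dimensions $5\leq n\leq314$ open.
\end{rem}

\end{document}
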